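\documentclass[11pt]{amsart}
\usepackage[left=1in, right=1in, top=1.2in, bottom=1.2in]{geometry}
\usepackage{amssymb, mathtools, enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\p}{\partial}
\newcommand{\wM}{\widetilde{M}}

\begin{document}

\title[Descending chains of primes and spectra of noetherian algebras]
{Descending chains of prime ideals, spectra of noetherian algebras, and the Dixmier-Moeglin equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic zero. We construct a left and right noetherian domain over $k$ whose nonzero proper ideals are all completely prime and form an infinite descending chain. This gives a negative answer to the long-standing question of whether noetherian rings satisfy the descending chain condition on prime ideals. More generally, we show that a topological space embeds in the prime spectrum of a countable noetherian domain if and only if it is noetherian, $T_0$, and has a countable base. Finally, we find the primitive, rational, and locally closed prime ideals of the algebras we construct, and we see that the Dixmier-Moeglin equivalence holds for them exactly when the spectrum is finite.
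\end{abstract}

\maketitle

\section{Introduction}

The simple modules of a noetherian algebra $R$ can rarely be classified, and much of the representation theory of such algebras is therefore organized around the space $\Spec(R)$ of prime ideals. The guiding principle is the \emph{Dixmier-Moeglin equivalence}. When it holds, a prime $P$ is primitive if and only if it is a locally closed point of $\Spec(R)$, and this happens if and only if $P$ is \emph{rational}, meaning that the centre of the Goldie quotient ring of $R/P$ is algebraic over the base field $k$. We refer to \cite{Bell} for a survey. Bell, Wang, and Yee \cite{BWY} proved that when $\dim_k(R)<|k|$, the validity of the equivalence depends only on the homeomorphism type of $\Spec(R)$. One is thus led to ask what the spectrum of a noetherian algebra can look like.

Without chain conditions, Hochster \cite{Hoc} showed that every spectral space is the spectrum of a commutative ring. For commutative noetherian rings, on the other hand, Krull's height theorem imposes a strong restriction: every prime has finite height, and so the primes satisfy the descending chain condition. This chain condition also holds for noetherian PI rings \cite{Sm} and for noetherian algebras of finite Krull or Gelfand-Kirillov dimension. Jategaonkar \cite{Jat} showed in 1969 that it can fail in rings that are noetherian on one side only. Whether it holds in every left and right noetherian ring is one of the basic test problems of the subject (see \cite[Appendix]{GW}), and to our knowledge it has remained open.

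Our main result is that it does not. Throughout, a ring is called noetherian if it is both left and right noetherian.

\begin{theorem}\label{thm:main1}
Let $k$ be a field of characteristic zero. Then there is a noetherian $k$-algebra $R$ that is a domain and whose nonzero proper ideals form a chain
$$P_1\supsetneq P_2\supsetneq P_3\supsetneq\cdots$$
of completely prime ideals. In particular, $R$ does not satisfy the descending chain condition on prime ideals, every nonzero prime of $R$ has infinite height, and $R$ has no prime of height one.
\end{theorem}

In fact, for countable noetherian rings, the subspaces of the spectrum are subject to no restrictions other than the obvious ones.

\begin{theorem}\label{thm:main2}
For a topological space $X$ the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ is homeomorphic to a subspace of the spectrum of a countable noetherian domain;
\item[(b)] $X$ is homeomorphic to a subspace of the spectrum of a countable left noetherian ring;
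\item[(c)] $X$ is a noetherian $T_0$-space with a countable base.
\end{enumerate}
In particular, for each countable ordinal $\alpha$ there is a noetherian domain with a strictly descending chain of prime ideals indexed by $\alpha$.
\end{theorem}

Both theorems come from a single construction. A \emph{down-set} of a poset $I$ is a subset $T$ that contains $\dn j:=\{i\colon i\le j\}$ whenever $j\in T$. We call $I$ \emph{admissible} if each $\dn j$ is finite and $I$ has no infinite antichain.

\begin{theorem}\label{thm:main3}
Let $k$ be a field of characteristic zero and let $I$ be an admissible poset. Then there is a noetherian $k$-algebra $R(I)$, which is a domain and is countable if $k$ is, together with an inclusion-reversing bijection $T\mapsto P_T$ from the down-sets of $I$ to $\Spec(R(I))$, such that:
\begin{enumerate}
\item[(a)] the sets $\{P_T\colon j\in T\}$, for $j\in I$, form a subbase of the Zariski topology;
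\item[(b)] every $P_T$ is completely prime and rational;
\item[(c)] $P_T$ is primitive if and only if it is locally closed, and this occurs exactly when $T$ is finite.
\end{enumerate}
Hence $R(I)$ satisfies the Dixmier-Moeglin equivalence if and only if $I$ is finite.
\end{theorem}

We briefly describe the construction and its sources. When $I$ is a point, $R(I)$ is the idealizer $k+wk(y)[w]$, where $wy-yw=1$; this is a ring of the kind introduced by Robson \cite{Rob}. In general $R(I)$ is built from a nest of such idealizers, with one variable for each element of $I$. If the variables are adjoined independently and $I$ is infinite, the result is not noetherian. We therefore adjoin a generic function along with each variable, and then keep only those differential operators that are unchanged by reparametrizations of the variables. The effect is that a system of equations in the earlier variables admits no essentially new equations in the later ones.

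The use of idealizers to build noetherian rings with unusual ideals goes back to Stafford \cite{St1}, and idealizers also appear in the recent counterexample to Jacobson's conjecture \cite{JC}. The reduction of their chain conditions to the finiteness of certain kernels, which we use in Lemma \ref{lem:restrict}, is a known technique \cite{Rob, St1, Rog}. The principle that generic coefficients leave few one-sided ideals is familiar from the work of Stafford on Weyl algebras \cite{St2} and of McConnell and Pettit on quantum tori \cite{MP}. Our proofs, however, use only standard facts about Ore extensions and localization \cite{GW} and about well-quasi-orders \cite{Hig}.

The paper is organized as follows. In \S2 we define an algebra $E$ of invariant differential operators, and in \S3 we prove that it is left noetherian. In \S4 we define the subalgebra $R(I)$ of $E$ and find its ideals. In \S5 we show that $R(I)$ is noetherian. Finally, in \S6 we deduce Theorems \ref{thm:main1}--\ref{thm:main3}.

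\section{Invariant differential operators}

In this section we construct the algebra in which our examples live. We fix a field $k$ of characteristic zero and an admissible poset $I$. The elements $j$ with a given value of $|\dn j|$ form an antichain, so $I$ is countable. Moreover $I$ is a well-quasi-order, which gives the following.
\begin{enumerate}
\item[(P1)] The down-sets of $I$ satisfy the descending chain condition.
\item[(P2)] Every down-set is a finite union of directed down-sets.
\item[(P3)] The upward closed families of finite down-sets satisfy the ascending chain condition.
\end{enumerate}
Here (P1) is one of the equivalent definitions of a well-quasi-order, and (P3) follows from Higman's lemma \cite{Hig}. Property (P2) follows from (P1), since a nonempty down-set that is not directed is the union of two smaller ones.

We will repeatedly use the following form of \emph{descent}. Suppose that a set of derivations of a field $K$, with common field of constants $K_0$, acts on $K\otimes_{K_0}V$ through the first factor. Then every $K$-subspace $Y$ that these derivations preserve is spanned by $Y\cap V$. Indeed, we may assume that $V$ is finite-dimensional, and then the derivations kill the reduced row echelon basis of $Y$.

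Multi-indices are finitely supported functions $I\to\mathbb{Z}_{\ge0}$, and $e_i$ denotes the characteristic function of $\{i\}$. Let $L$ be the field of rational functions over $k$ in indeterminates $u_j$ and $y_{j,\alpha}$, where $j\in I$ and $\alpha$ is supported on $\dn j$. We put $y_j=y_{j,0}$ and define commuting $k$-derivations $\p_i$ of $L$ by
$$\p_i(u_j)=\delta_{ij},\qquad
\p_i(y_{j,\alpha})=\begin{cases}y_{j,\alpha+e_i}&\text{if } i\le j,\\ 0&\text{otherwise.}\end{cases}$$
Thus $y_j$ is a generic function of the variables $u_i$ with $i\le j$. Let $D=L[\p_i\colon i\in I]$ be the corresponding ring of differential operators, which is an Ore domain. We write $\p_i(c)$ for a derivative and $\p_ic$ for a product in $D$.

For $W\subseteq I$ we let $L[W]$ be the subring generated by $L$ and the $\p_i$ with $i\in W$. For a down-set $T$ we put
$$L_T=k(u_j,y_{j,\alpha}\colon j\in T),\qquad D_T=L_T[T].$$
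Notice that $D_T$ commutes with $u_j$ and $\p_j$ for $j\notin T$. We also put $\theta_{j,\alpha}=\p/\p y_{j,\alpha}$. As derivations of $L$ we have
\begin{equation}\label{eq:theta}
[\theta_{j,\alpha},\p_i]=\theta_{j,\alpha-e_i},
\end{equation}
where the right side is zero if $\alpha_i=0$.

For $j\in I$ and $f\in k[u_j]$, let $\eta_{j,f}$ be the $k$-derivation of $L$ given by
$$\eta_{j,f}(u_l)=0,\qquad \eta_{j,f}(y_{l,\alpha})=\p^\alpha\bigl(f\,\p_j(y_l)\bigr).$$
It commutes with every $\p_i$, so it extends to a derivation of $D$ that kills the $\p_i$. We define a derivation of $D$ by
$$\xi_{j,f}=\ad(\p_jf)-\eta_{j,f}.$$
Geometrically, this is the effect of an infinitesimal change of the coordinate $u_j$ on operators acting on densities. Put
$$g_l=\p_l(y_l),\qquad w_l=\p_l\,g_l^{-1}.$$
For $\xi=\xi_{j,f}$ we have $\xi(u_l)=\delta_{jl}f$, $\xi(y_l)=0$, and $\xi(\p_l)=-\delta_{jl}\,\p_lf'$. Since $g_l=[\p_l,y_l]$, it follows that
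\begin{equation}\label{eq:xi}
\xi(g_l)=-\delta_{jl}f'g_l,\qquad \xi(w_l)=0.
\end{equation}

We let $E\subseteq D$ be the subalgebra killed by all of the $\xi_{j,f}$, and we put
$$F=E\cap L,\qquad E_T=E\cap D_T,\qquad F_T=E\cap L_T.$$
The derivation $\xi_{j,f}$ preserves $D_T$, and it kills $D_T$ if $j\notin T$. Hence $L_T$, $D_T$, $F_T$, and $E_T$ are the objects obtained by applying our construction to the admissible poset $T$. We write $v_l=g_l^{-1}\p_l$ for the derivation of $L$ induced by $\ad(w_l)$; it commutes with every $\xi_{j,f}$. A subspace preserved by all of the $\xi_{j,f}$ will be called \emph{stable}.

Comparing leading terms shows that the ordered monomials in the $w_l$, $l\in T$, form a left $L_T$-basis of $D_T$. By \eqref{eq:xi} they form a left $F_T$-basis of $E_T$, and so
$$D_T=L_T\otimes_{F_T}E_T.$$
In particular $D=L\otimes_FE$, and $J\mapsto DJ$ is an injection from the left ideals of $E$ to the stable left ideals of $D$. In the same way, if $\{c_\mu\}$ is a basis of $L$ over $F_T$ containing $1$, then the elements $c_\mu\p^\beta$, with $\beta$ supported off $T$, form a basis of $D$ as a right $E_T$-module. Consequently
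\begin{equation}\label{eq:free}
DX\cap E_T=E_TX\qquad\text{for every } X\subseteq E_T.
\end{equation}

\begin{lemma}\label{lem:fields}
Let $T$ be a down-set and let $i$ be a minimal element of $I\setminus T$.
\begin{enumerate}
\item[(a)] The kernel of $\p_i$ on $L_{T\cup\{i\}}$ is $L_T$.
\item[(b)] There is an $F_T$-linear map $\tau\colon F_{T\cup\{i\}}\to F_T$ with $\tau(1)=1$ that commutes with $v_l$ for all $l\in T\setminus\dn i$, and that sends $F_{S\cup\{i\}}$ into $F_S$ for each down-set $S$ with $\dn i\setminus\{i\}\subseteq S\subseteq T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $c\in L_{T\cup\{i\}}$ involves some $y_{i,\alpha}$, and choose such an $\alpha$ with $\alpha_i$ maximal. By \eqref{eq:theta} we have $\theta_{i,\alpha+e_i}(\p_i(c))=\theta_{i,\alpha}(c)\neq0$. Thus the kernel lies in $L_T(u_i)$, where $\p_i=\p/\p u_i$. This proves (a).

For (b), let $Z\subseteq F_{\dn i}$ consist of $y_i$ and the elements $v_i^mv^\gamma(y_i)$, where $m\ge0$ and $\gamma\neq0$ is supported on $\dn i\setminus\{i\}$. The factors of $v^\gamma$ are taken in some fixed order. Put $h_m=v_i^m(u_i)$, and let $S$ be as in the statement. Then $h_0=u_i$, $h_1=g_i^{-1}$, and
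$$h_m=-g_i^{-m-1}y_{i,me_i}+\cdots\quad(m\ge2),\qquad
v_i^mv^\gamma(y_i)=g_i^{-m}\Bigl(\prod_lg_l^{-\gamma_l}\Bigr)y_{i,\gamma+me_i}+\cdots,$$
where the omitted terms are rational functions over $L_S$ in derivatives of $y_i$ of lower order. This change of variables is triangular, so $Z$ and the $h_m$ are algebraically independent generators of $L_{S\cup\{i\}}$ over $L_S$.

We claim that $F_{S\cup\{i\}}=F_S(Z)$. Let $c\in F_{S\cup\{i\}}$ lie in $L_S(Z,h_0,\ldots,h_n)$. Since $\xi_{i,f}$ kills $L_S(Z)$, we have
$$0=\xi_{i,f}(c)=\sum_{m=0}^nv_i^m(f)\,\frac{\p c}{\p h_m}\qquad\text{for all } f\in k[u_i].$$
The Wronskian of $1,u_i,\ldots,u_i^n$ with respect to $v_i$ is nonzero, so $c\in L_S(Z)$. Write $c=a/b$ with $a,b\in L_S[Z]$ coprime and with one coefficient of $b$ equal to $1$. Each $\xi=\xi_{j,f}$ acts on $L_S[Z]$ coefficientwise, and $\xi(a)b=a\xi(b)$. Thus $\xi(b)$ is a scalar multiple of $b$, and our normalization forces $\xi(b)=0=\xi(a)$. This proves the claim.

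Now order the free abelian group $\Gamma$ on $Z$, embed $F_T(Z)$ in the field $F_T((\Gamma))$ of Hahn series, and let $\tau$ be the constant term. The subfield $F_S(Z)$ is carried into $F_S((\Gamma))$. If $l\in T\setminus\dn i$, then $v_l$ preserves $F_T$ and kills $Z$, so it acts on the expansions coefficientwise. Hence $\tau$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:simple}
If $S$ is a finite down-set, then $E_S$ is a simple ring with centre $k$.
\end{lemma}

\begin{proof}
The matrix $(\p_l(y_j))_{l,j\in S}$ is triangular and invertible. Looking at principal symbols, we see that if $a\in E_S$ has order $n>0$, then $[a,y_j]$ is nonzero of order $n-1$ for some $j\in S$. So every nonzero ideal contains a nonzero element of the field $F_S$, and the centre lies in $F_S$. A central element is killed by $\p_l$ for all $l\in S$, and it therefore lies in $k$ by repeated use of Lemma \ref{lem:fields}(a).
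\end{proof}

\section{Generic functions and left ideals}

In this section we prove that $E$ is left noetherian, even though $D$ is not when $I$ is infinite. All modules are left modules unless we say otherwise.

Let $W\subseteq I$. The derivations $\p_i$ with $i\notin W$ extend to the quotient division ring of $L[W]$, and the nonzero elements of $L[W]$ form an Ore set in $D$. We use the terms \emph{$W$-torsion} and \emph{$W$-torsion-free} with respect to this Ore set. For a left ideal $J$ of $D$ we let $J^W/J$ be the $W$-torsion submodule of $D/J$. If $J$ is stable then so is $J^W$, because $b\,\xi(a)=\xi(ba)-\xi(b)a$ for every derivation $\xi$. We say that $J$ is \emph{defined over} a down-set $S$ if it is generated by $J\cap D_S$.

\begin{lemma}\label{lem:sat}
If $J$ is defined over a finite down-set $S$, then so is $J^W$, and $J^W=J^{W\cap S}$.
\end{lemma}

\begin{proof}
Let $J'/(J\cap D_S)$ be the torsion submodule of $D_S/(J\cap D_S)$ with respect to $L_S[W\cap S]$, and put $M=D_S/J'$. Then $J\subseteq DJ'\subseteq J^{W\cap S}\subseteq J^W$. It therefore suffices to show that $D/DJ'=D\otimes_{D_S}M$ is $W$-torsion-free.

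Finitely generated torsion-free modules over the noetherian domain $L_S[W\cap S]$ embed in free modules. It follows that $M_1=L\otimes_{L_S}M$ is torsion-free over $L[W\cap S]$. We have $D\otimes_{D_S}M=\bigoplus_\beta\p^\beta M_1$, with $\beta$ supported off $S$. An element of $L[W]$ can be written as $\sum_\gamma\p^\gamma b_\gamma$, with $\gamma$ supported on $W\setminus S$ and $b_\gamma\in L[W\cap S]$. Fix a monomial order. If this element has leading term $\p^\gamma b_\gamma$, and we apply it to an element with leading term $\p^\beta m$, then the result has the nonzero leading term $\p^{\beta+\gamma}b_\gamma m$.
\end{proof}

For the next two lemmas, $T$ is a down-set, $M$ is an $E_T$-module, and
$$\wM=D\otimes_{E_T}M\supseteq M.$$
The $\xi_{j,f}$ act on $\wM$ through the first factor. For $j\notin T$ we let $\theta_{j,\alpha}$ and $\p/\p u_j$ act on $\sum c_\beta\p^\beta\in D$ through the coefficients $c_\beta\in L$. These maps are right $D_T$-linear, so they too act on $\wM$. We say that a submodule is \emph{independent of $y_j$} if it is preserved by $\theta_{j,\alpha}$ for every $\alpha$.

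The first lemma shows that a torsion submodule cannot depend on a generic function.

\begin{lemma}\label{lem:generic}
Let $j\notin T$, let $W\subseteq I$, and let $Y_0\subseteq Y$ be $D$-submodules of $\wM$. Suppose that $\wM/Y$ is $W$-torsion-free, that $Y/Y_0$ is $(W\cup\dn j)$-torsion, and that $Y_0$ is generated by elements killed by every $\theta_{j,\alpha}$. Then $Y$ is independent of $y_j$.
\end{lemma}

\begin{proof}
Take commuting indeterminates $t_i$ for $i\le j$, and put $t_i=0$ for all other $i$. We make $\Omega=(\wM/Y)[t_i\colon i\le j]$ into a $D$-module by letting $L$ act on the coefficients and letting $\p_i$ act as $\p_i+t_i$. For $x\in\wM$ and $c\in L$ we have, using \eqref{eq:theta},
$$\theta_{j,\alpha}(cx)=c\,\theta_{j,\alpha}(x)+\theta_{j,\alpha}(c)x,\qquad
\theta_{j,\alpha}(\p_ix)=\p_i\theta_{j,\alpha}(x)+\theta_{j,\alpha-e_i}(x).$$
Hence the map
$$\phi\colon Y\to\Omega,\qquad \phi(x)=\sum_\alpha\bigl(\theta_{j,\alpha}(x)+Y\bigr)t^\alpha,$$
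is $D$-linear. It vanishes on $Y_0$, so its image is $(W\cup\dn j)$-torsion.

On the other hand, $\Omega$ is $(W\cup\dn j)$-torsion-free. To see this, write a nonzero element of $L[W\cup\dn j]$ as $b=\sum b_\gamma\p^\gamma$, with $\gamma$ supported on $\dn j$ and $b_\gamma\in L[W\setminus\dn j]$. Let $\gamma$ be the largest exponent occurring, in a fixed monomial order. If $\omega\in\Omega$ has leading term $qt^\beta$, then the coefficient of $t^{\beta+\gamma}$ in $b\omega$ is $b_\gamma q\neq0$. Thus $\phi=0$, as required.
\end{proof}

The second lemma shows that a stable submodule that does not depend on the new functions does not involve the new variables at all.

\begin{lemma}\label{lem:induced}
Let $Y$ be a stable $D$-submodule of $\wM$ that is independent of $y_j$ for every $j\notin T$. Then $Y=D(Y\cap M)$.
\end{lemma}

\begin{proof}
Let $j\notin T$. On coefficients, each of $\eta_{j,f}$ and $\p_j-\p/\p u_j$ is a locally finite $L$-linear combination of the $\theta_{l,\alpha}$ with $l\ge j$, and all such $l$ lie outside $T$. Since $Y$ is stable, it is therefore preserved by the maps
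$$\ad(\p_jf)\colon a\otimes m\mapsto[\p_jf,a]\otimes m\qquad(f\in k[u_j]).$$
Taking $f=1$, we see that it is also preserved by $\p/\p u_j$.

Put $M_1=D_T\otimes_{E_T}M=L_T\otimes_{F_T}M$ and $V=\bigoplus_\beta\p^\beta M_1$, with $\beta$ supported off $T$. Then $\wM=L\otimes_{L_T}V$. The derivations $\theta_{j,\alpha}$ and $\p/\p u_j$ with $j\notin T$ have field of constants $L_T$, so $Y$ is spanned by $Y\cap V$ by descent. Since $\ad(\p_ju_j)$ acts on $\p^\beta M_1$ as the scalar $-\beta_j$, the space $Y\cap V$ is spanned by elements of the form $\p^\beta m$ with $m\in M_1$. A direct computation gives
$$\ad(\p_ju_j^2)(\p^\beta m)=-2\beta_ju_j\,\p^\beta m-\beta_j(\beta_j+1)\,\p^{\beta-e_j}m.$$
As $\beta_j(\beta_j+1)\neq0$ for $\beta_j\ge1$, induction shows that $\p^\beta m\in Y$ implies $m\in Y$. Thus $Y=D(Y\cap M_1)$. Finally, $Y\cap M_1$ is a stable $L_T$-subspace of $L_T\otimes_{F_T}M$, so it is spanned by $Y\cap M$.
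\end{proof}

\begin{proposition}\label{prop:E}
The algebra $E$ is left noetherian.
\end{proposition}

\begin{proof}
Suppose that it is not. We consider data consisting of
\begin{itemize}
\item a down-set $W$;
\item an ascending chain $J_1\subseteq J_2\subseteq\cdots$ of stable left ideals of $D$ that does not terminate, with each $D/J_n$ being $W$-torsion-free;
\item finite down-sets $S_n$ such that $J_n$ is defined over $S_n$.
\end{itemize}
A strictly ascending chain of finitely generated left ideals of $E$ provides such data with $W=\emptyset$. Let $Z$ be the down-set generated by $\bigcup_nS_n\setminus W$. By (P1) we may choose the data so that $Z$ is minimal. We may also assume that each $S_n$ is a minimal down-set over which $J_n$ is defined.

Suppose first that $Z$ is finite. The $J_n$ are generated by elements of $L[W\cup Z]$. On inverting the nonzero elements of $L[W]$, this ring becomes an iterated Ore extension of a division ring in finitely many variables, and so it becomes noetherian. Hence the localizations of the $J_n$ are eventually equal. Since $J_n=J_n^W$, the chain terminates, which is a contradiction.

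Thus $Z$ is infinite. By taking an irredundant decomposition in (P2), we can write $Z=U\cup Z_1$, where $U$ is an infinite directed down-set and $Z_1\subsetneq Z$ is a down-set. Put $J_n'=J_n^{W\cup U}$. We claim that for each $n$ there is some $m>n$ with $J_m\not\subseteq J_n'$.

Since $U$ is infinite and directed, it has an element that lies above every element of $U\cap S_n$ and outside the finite down-set $S_1\cup\cdots\cup S_n$. By the definition of $Z$, this element lies below a maximal element $j$ of some $S_m$. Then $m>n$, $j\notin S_n$, and $(W\cup U)\cap S_n\subseteq W\cup\dn j$. Suppose that $J_m\subseteq J_n'$. By Lemma \ref{lem:sat}, the module $J_m/J_n$ is then $(W\cup\dn j)$-torsion. Applying Lemma \ref{lem:generic} with $T=\emptyset$, $M=k$, $Y_0=J_n$, and $Y=J_m$, we find that $J_m$ is independent of $y_j$. Hence so is $J_m\cap D_{S_m}$. We now apply Lemma \ref{lem:induced} to the poset $S_m$, with $T=S_m\setminus\{j\}$ and $M=E_T$. It shows that $J_m$ is defined over $S_m\setminus\{j\}$, contrary to the minimality of $S_m$. This proves the claim.

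The chain of stable left ideals $J_n'$ therefore does not terminate. Each $D/J_n'$ is $(W\cup U)$-torsion-free, and $J_n'$ is defined over $S_n$ by Lemma \ref{lem:sat}. But $\bigcup_nS_n\setminus(W\cup U)\subseteq Z_1$, and this contradicts the minimality of $Z$.
\end{proof}

\section{The algebras and their ideals}

In this section we define $R(I)$, along with a family of overrings that will be used in the proof that it is noetherian. For a finite set $V\subseteq I$ we put
$$\p_V=\prod_{l\in V}\p_l,\qquad g_V=\prod_{l\in V}g_l,\qquad p_V=\p_V\,g_V^{-1}.$$
Since $\p_l$ commutes with $g_j$ unless $l\le j$, the element $p_V$ is the product of the $w_l$, $l\in V$, written in any order in which smaller indices come first. In particular $p_V\in E$.

For a finite down-set $S$ we define
$$A_S=\bigoplus_{S'\supseteq S}p_{S'\setminus S}E_{S'},\qquad\text{and we put}\qquad R(I)=A_\emptyset,$$
where $S'$ runs over the finite down-sets containing $S$. Because $D$ is a domain, the summand indexed by $S'$ equals $E\cap\p_{S'\setminus S}D_{S'}$. The sum is direct: we have
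\begin{equation}\label{eq:normal}
D=\bigoplus_\beta\p^\beta L[S]\qquad(\beta\text{ supported off } S),
\end{equation}
and $\p_{S'\setminus S}D_{S'}$ involves only those $\beta$ whose support is exactly $S'\setminus S$. Since $D_{S'}$ commutes with $\p_{S''\setminus S'}$, the product of the summands indexed by $S'$ and $S''$ lies in the summand indexed by $S'\cup S''$. Thus $A_S$ is a subalgebra of $E$ containing $E_S$.

If $S\subseteq S_1$, then $A_S\subseteq A_{S_1}$, because $\p_{S'\setminus S}D_{S'}\subseteq\p_{S'\setminus S_1}D_{S'\cup S_1}$. The union of all the $A_S$ is $E$. Moreover $p_{S_1\setminus S}A_{S_1}$ is a nonzero ideal of $A_S$, since it is the sum of the summands with $S'\supseteq S_1$.

For a down-set $T\supseteq S$ we let $A_S(T)$ be the sum of the summands with $S'\subseteq T$, and we let $P_{S,T}$ be the sum of the others. Then $P_{S,T}$ is an ideal and $A_S=A_S(T)\oplus P_{S,T}$. The subalgebra $A_S(T)$ is the one obtained by applying our construction to the poset $T$. We write $R(T)=A_\emptyset(T)$ and $P_T=P_{\emptyset,T}$.

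\begin{lemma}\label{lem:ideals}
The ideals of $A_S$ are the sums $\bigoplus_{S'\in\mathcal{U}}p_{S'\setminus S}E_{S'}$, where $\mathcal{U}$ is an upward closed family of finite down-sets containing $S$. They are idempotent and satisfy the ascending chain condition. The prime ideals are the $P_{S,T}$, and these are completely prime.
\end{lemma}

\begin{proof}
Write $C_{S'}=p_{S'\setminus S}E_{S'}$. The sums in the statement are clearly ideals. By Lemma \ref{lem:simple},
\begin{equation}\label{eq:heart}
C_{S'}\,b\,C_{S'}=C_{S'}\qquad\text{for all nonzero } b\in A_S(S').
\end{equation}
Let $\mathfrak{a}$ be an ideal, let $a\in\mathfrak{a}$, and let $a|_{S'}$ be the projection of $a$ to $A_S(S')$. We claim that $C_{S'}\subseteq\mathfrak{a}$ whenever $a|_{S'}\neq0$. Choose an arbitrarily large finite down-set $S^*$ with $a\in A_S(S^*)$, and use downward induction on $S'\subseteq S^*$. For $c,c'\in C_{S'}$, the element $c(a-a|_{S'})c'$ lies in the sum of the $C_{S''}$ with $S'\subsetneq S''\subseteq S^*$, and this sum is contained in $\mathfrak{a}$ by induction. So $c\,a|_{S'}\,c'\in\mathfrak{a}$, and the claim follows from \eqref{eq:heart}. Thus $\mathfrak{a}$ has the stated form.

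The ascending chain condition is now (P3), and taking $b=1$ in \eqref{eq:heart} shows that the product of two ideals is their intersection. Let $P$ be prime. The family of $S'$ with $C_{S'}\not\subseteq P$ is nonempty, downward closed, and closed under finite unions. Hence $P=P_{S,T}$, where $T$ is the union of this family. Conversely, $A_S/P_{S,T}\cong A_S(T)$ is a domain.
\end{proof}

The next lemma allows us to work on one side only.

\begin{lemma}\label{lem:op}
The algebra $R(I)$ has an anti-automorphism that preserves every ideal.
\end{lemma}

\begin{proof}
Let $*$ be the involution of $D$ that fixes $L$ and sends $\p_l$ to $-\p_l$. For a finite down-set $S$, the involution $e\mapsto g_Se^*g_S^{-1}$ of $D_S$ fixes $F_S$. It sends $w_l$ to $-g_{S\setminus\{l\}}w_lg_{S\setminus\{l\}}^{-1}$, which lies in $E_S$ by \eqref{eq:xi}, because $w_l$ commutes with $u_j$ for $j\neq l$. So it preserves $E_S$, and we can define a linear bijection $\sigma$ of $R(I)$ by
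$$\sigma(p_Se)=(-1)^{|S|}p_S\,g_Se^*g_S^{-1}\qquad(e\in E_S).$$
In the quotient division ring of $D$ we have $\sigma(x)=\p_Sx^*\p_S^{-1}$ for $x\in p_SE_S$. This formula is unchanged if $\p_S$ is replaced by $\p_{S_1}$ with $S_1\supseteq S$. Hence $\sigma(x)=\p_{S_1}x^*\p_{S_1}^{-1}$ for all $x\in R(S_1)$, and so $\sigma$ reverses products. It preserves each summand, and therefore each ideal.
\end{proof}

\begin{lemma}\label{lem:pure}
If $S$ is a finite down-set and $X\subseteq E_S$, then $A_S\cap EX=A_SX$.
\end{lemma}

\begin{proof}
Let $a=\sum_{S'}p_{S'\setminus S}\,a_{S'}$ lie in $EX$, where $a_{S'}\in E_{S'}$. Fix $S'$ and put $V=S'\setminus S$. Write $g_V^{-1}a_{S'}=\sum_\gamma\p^\gamma c_\gamma$, with $\gamma$ supported on $V$ and $c_\gamma\in L[S]$. Then $c_\gamma$ is the coefficient of $\p_V\p^\gamma$ in the decomposition \eqref{eq:normal} of $a$. Since $DX=\bigoplus_\beta\p^\beta L[S]X$, each $c_\gamma$ lies in $DX$. Hence $a_{S'}\in DX\cap E_{S'}=E_{S'}X$ by \eqref{eq:free}, and so $a\in A_SX$.
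\end{proof}

\section{Idealizers and the noetherian property}

In this section we pass from $E$ to $R(I)$, one variable at a time. For the next two lemmas we fix a finite down-set $S$ and a minimal element $i$ of $I\setminus S$. Both $I'=\{j\colon j\not\ge i\}$ and $I''=I'\cup\{i\}$ are down-sets. We put
$$w=w_i,\qquad A=A_{S\cup\{i\}},\qquad B=A_S,\qquad B_0=A_S(I'),$$
so that $B=B_0\oplus wA$ and $wA$ is an ideal of $B$.

For $e\in E_{I'}$ let $e^\flat=g_ieg_i^{-1}$. Since $e$ commutes with $u_i$ and $\p_i$, we have $e^\flat\in E_{I''}$ by \eqref{eq:xi}, and $ew=we^\flat$. The map $\flat$ fixes $F_{I'}$, and $w_l^\flat-w_l\in F_{\dn i}$ for $l\in I'$. If $l\in I'\setminus S$, then $l\not\le i$ and so $w_l^\flat=w_l$. It follows that $B_0^\flat\subseteq A$. Setting $(wa)^\flat=aw$ for $a\in A$, we obtain a map $\flat\colon B\to A$ with $bw=wb^\flat$ for all $b\in B$. This identity shows that $\flat$ is a ring homomorphism.

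\begin{lemma}\label{lem:kernel}
Let $Q$ be an $E$-module and let $K=\{q\in Q\colon wq=0\}$. If $q,q_1,\ldots,q_r\in K$ and $q\in\sum_\mu Aq_\mu$, then $q\in\sum_\mu B_0^\flat q_\mu$.
\end{lemma}

\begin{proof}
The space $K$ is preserved by $E_{I'}^\flat$. The algebra $E_{I''}$ is generated by $F_{I''}$, $w$, and the $w_l^\flat$ with $l\in I'$, so $M=F_{I''}K$ is an $E_{I''}$-submodule of $Q$. The kernel of the multiplication map $F_{I''}\otimes_{F_{I'}}K\to M$ is preserved by $v_i\otimes1$ and meets $K$ trivially. By Lemma \ref{lem:fields}(a) and descent, we therefore have
\begin{equation}\label{eq:M}
M\cong F_{I''}\otimes_{F_{I'}}K.
\end{equation}

Next let $Y$ be the kernel of the natural map $\wM=D\otimes_{E_{I''}}M\to D\otimes_EQ$. It is stable, and $Y\cap M=0$ because $Q$ embeds in $D\otimes_EQ=L\otimes_FQ$. The module $\wM$ is generated by elements killed by $w$, so it is $\{i\}$-torsion. Every $j\notin I''$ satisfies $j>i$. Thus Lemma \ref{lem:generic}, with $W=\emptyset$ and $Y_0=0$, shows that $Y$ is independent of $y_j$ for all such $j$. By Lemma \ref{lem:induced} we get $Y=0$.

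Write $q=\sum a_\mu q_\mu$ with $a_\mu\in A$. Since $Y=0$, we have $1\otimes q=\sum a_\mu\otimes q_\mu$ in $\wM$. The summands of $A$ that do not belong to $A_{S\cup\{i\}}(I'')$ lie in $\sum_{j\notin I''}\p_jD$, and $M$ embeds in
$$\wM\Big/\sum_{j\notin I''}\p_j\wM\;\cong\;L\otimes_{F_{I''}}M.$$
We may therefore replace each $a_\mu$ by its projection to $A_{S\cup\{i\}}(I'')$. For a finite down-set $S'$ with $S\subseteq S'\subseteq I'$ we have $E_{S'\cup\{i\}}q_\mu=F_{S'\cup\{i\}}E_{S'}^\flat q_\mu$. So $q$ is a sum of terms of the form
$$p_{S'\setminus S}\,c\,e^\flat q_\mu,\qquad c\in F_{S'\cup\{i\}},\quad e\in E_{S'}.$$

Let $\tau$ be given by Lemma \ref{lem:fields}(b) for $T=I'$. By \eqref{eq:M} it induces a map $\tau\otimes1\colon M\to K$ that is the identity on $K$. For $l\in I'\setminus S$ we have $w_l(c\otimes x)=v_l(c)\otimes x+c\otimes w_lx$, so $\tau\otimes1$ commutes with $w_l$, and hence with $p_{S'\setminus S}$. Thus it fixes $q$ and sends the displayed term to $(p_{S'\setminus S}\,\tau(c)e)^\flat q_\mu$. Since $\tau(c)\in F_{S'}$, this element lies in $B_0^\flat q_\mu$.
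\end{proof}

\begin{lemma}\label{lem:restrict}
Suppose that $B_0$ is left noetherian.
\begin{enumerate}
\item[(a)] Every noetherian $A$-module is noetherian over $B^\flat$.
\item[(b)] If $X\subseteq B$ and $A/AX$ is a noetherian $A$-module, then $B/BX$ is a noetherian $B$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the kernel of $w$ on any noetherian $A$-module $Q$ is noetherian over $B_0^\flat$. Since $A$ has the ascending chain condition on ideals, every nonzero $A$-module has a nonzero submodule whose annihilator is maximal among the annihilators of nonzero submodules, and such an annihilator is prime. So $Q$ has a finite filtration by modules of this kind. Taking the kernel of $w$ is left exact. By Lemma \ref{lem:ideals}, we may therefore assume that all nonzero submodules of $Q$ have the same annihilator $P_{S\cup\{i\},T}$.

Put $A'=A_{S\cup\{i\}}(T)$. We claim that $Q$ embeds in $E_T\otimes_{A'}Q$. If $1\otimes q=0$, then this equation already holds in $A_{S_1}(T)\otimes_{A'}Q$ for some finite down-set $S_1$ with $S\cup\{i\}\subseteq S_1\subseteq T$. Let $c$ belong to the nonzero ideal $p_{S_1\setminus(S\cup\{i\})}A_{S_1}(T)$ of $A'$. Then $a\otimes x\mapsto(ca)x$ is a well-defined map from this tensor product to $Q$, and so $cq=0$. Our assumption on $Q$ now gives $q=0$, proving the claim.

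The $A'$-submodule of $Q$ generated by the kernel of $w$ is generated by finitely many elements of that kernel. By Lemma \ref{lem:kernel}, applied to the poset $T$, the same elements generate the kernel over $B_0^\flat$. Since $B_0$ is left noetherian, the kernel is noetherian.

To prove (a), let $N_1\subseteq N_2\subseteq\cdots$ be $B^\flat$-submodules of a noetherian $A$-module $Q$. Since $Aw\subseteq B^\flat$, we have $AwN_n\subseteq N_n$. The $A$-submodules $AwN_n$ are all equal to some $N$ for large $n$. For such $n$, the module $N_n/N$ lies in the kernel of $w$ on $Q/N$, and so the chain terminates.

For (b), note that $B/wA\cong B_0$ is noetherian and that $wAX\subseteq BX$. The $B$-module $wA/wAX$ is isomorphic to $A/AX$ with $B$ acting through $\flat$, which is noetherian by (a). Hence $B/wAX$ is noetherian, and so is its quotient $B/BX$.
\end{proof}

We can now establish the chain condition.

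\begin{proposition}\label{prop:noeth}
The algebra $R(I)$ is left and right noetherian.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:op} it suffices to show that every $A_S$ is left noetherian. By (P1) we may assume inductively that $A_S(T)$ is left noetherian for every down-set $T\subsetneq I$ and every finite down-set $S\subseteq T$. The hypothesis of Lemma \ref{lem:restrict} then holds for all choices of $S$ and $i$.

Suppose that some $A_S$ is not left noetherian. Among all pairs $(S,X)$ for which $X$ is a finite subset of $A_S$ and $A_S/A_SX$ is not noetherian, choose one with $EX$ maximal. This is possible by Proposition \ref{prop:E}. By Lemma \ref{lem:restrict}(b), the module remains non-noetherian when we add a minimal element of $I\setminus S$ to $S$. After finitely many such steps we may assume that $X\subseteq E_S$.

Now let $a\in A_S\setminus A_SX$. By Lemma \ref{lem:pure} we have $EX+Ea\supsetneq EX$, so $A_S/(A_SX+A_Sa)$ is noetherian by our choice of $X$. Thus every proper quotient of $A_S/A_SX$ is noetherian. But then $A_S/A_SX$ is itself noetherian, which is a contradiction.
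\end{proof}

\section{Spectra and the Dixmier-Moeglin equivalence}

In this section we prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main3}]
The algebra $R(I)$ is a subalgebra of the domain $D$, which is countable if $k$ is, and it is noetherian by Proposition \ref{prop:noeth}. By Lemma \ref{lem:ideals} its primes are the completely prime ideals $P_T$. The same lemma shows that the open subsets of its spectrum are the unions of the sets $\{P_T\colon S\subseteq T\}$, with $S$ a finite down-set. This gives (a).

To finish the proof of (b), let $z=ab^{-1}$ be central in the quotient division ring of $R(T)\cong R(I)/P_T$, which we regard as a subring of that of $D$. Choose a finite down-set $S\subseteq T$ with $a,b\in R(S)$. Since $z$ commutes with $p_S$ and with $p_SE_S$, it commutes with $E_S$. So $\{e\in E_S\colon ze\in E_S\}$ is an ideal of $E_S$ containing $b$. By Lemma \ref{lem:simple} we get $z\in E_S$, and then $z\in k$.

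For (c), left and right primitivity agree by Lemma \ref{lem:op}. Suppose that $T$ is finite. Then $R(T)$ has finitely many primes, so $P_T$ is locally closed. The Jacobson radical of $R(T)$ is idempotent and finitely generated, so it is zero by Nakayama's lemma. Hence the zero ideal of the domain $R(T)$ is a finite intersection of primitive ideals, and so it is primitive.

Suppose instead that $T$ is infinite. Then $P_T$ is the intersection of the strictly larger primes $P_S$, where $S\subseteq T$ is a finite down-set, so it is not locally closed. Let $J$ be a maximal left ideal of $R(T)$. It has a finite generating set $X$, which lies in $R(S)$ for some finite down-set $S\subseteq T$. The projection $R(T)\to R(S)$ sends $J$ onto $R(S)X\subseteq J$, which does not contain $1$. By maximality, $J$ contains the kernel of this projection, and that kernel is a nonzero ideal. Thus $R(T)$ has no faithful simple module.
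\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Take $I=\{1<2<3<\cdots\}$ and $R=R(I)$. By Lemma \ref{lem:ideals}, the nonzero proper ideals of $R$ are the ideals
$$P_n=\bigoplus_{m\ge n}w_1w_2\cdots w_m\,E_{\{1,\ldots,m\}}=P_{\{1,\ldots,n-1\}}\qquad(n\ge1).$$
The result now follows from Theorem \ref{thm:main3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Clearly (a) implies (b). A countable left noetherian ring has only countably many ideals, so its spectrum has the properties in (c), and these pass to subspaces. Thus (b) implies (c).

Assume (c), and let $O_1,O_2,\ldots$ be a base for $X$. For $x\in X$ and $n\ge1$, let $O(x,n)$ be the intersection of those $O_m$ with $m\le n$ that contain $x$; an empty intersection is taken to be $X$. Let $I$ be the set of pairs $(n,O(x,n))$, ordered by
$$(n,O)\le(n',O')\iff n\le n'\text{ and }O\supseteq O'.$$
There are only finitely many pairs with a given first entry, so each $\dn j$ is finite. For the same reason, an infinite antichain would contain a sequence $(n_r,O(x_r,n_r))$ with $n_1<n_2<\cdots$. Since $X$ is noetherian, the union of the open sets $O(x_r,n_r)$ is a union of finitely many of them. So there are $r<s$ with $x_s\in O(x_r,n_r)$. But then $O(x_s,n_s)\subseteq O(x_r,n_r)$, and the two pairs are comparable. Hence $I$ is admissible.

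For $x\in X$ the set $T(x)=\{(n,O)\in I\colon x\in O\}$ is a down-set. Take $k=\mathbb{Q}$ and consider the map $X\to\Spec(R(I))$ given by $x\mapsto P_{T(x)}$. The preimage of the subbasic open set attached to $(n,O)$ in Theorem \ref{thm:main3}(a) is $O$, and these sets $O$ form a base for $X$. Since $X$ is $T_0$, the map is a homeomorphism onto its image. This proves (a).

For the last assertion, give a countable ordinal $\alpha$ the topology whose closed sets are the initial segments. This space satisfies (c). If $\beta<\gamma<\alpha$, then $\beta$ lies in the closure of $\gamma$, so the prime corresponding to $\beta$ properly contains the prime corresponding to $\gamma$.
\end{proof}

\begin{remark}
Theorem \ref{thm:main2} concerns subspaces, and we have not determined which spaces occur as the entire spectrum of a noetherian ring. Our construction also requires characteristic zero. Finally, when $I$ is infinite the algebra $R(I)$ is not finitely generated, and $\dim_kR(I)\ge|k|$. We do not know whether the spectrum in Theorem \ref{thm:main1} occurs for a finitely generated noetherian algebra over an uncountable field. By \cite[Lemma 2.3]{BWY}, the minimal prime of such an algebra would be rational, and so the Dixmier-Moeglin equivalence would fail for it as well.
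\end{remark}

\end{document}
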